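# Summarizing multivariate data in optimal space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a large set of points in $d$ dimensions, we often wish to replace it by a short summary from which the fraction of points in every axis-parallel box can be read off to within $\varepsilon$. The optimal size of such a summary is known on the line and, through work of Wei and Yi, in the plane. In every higher dimension the known upper and lower bounds differ by a power of $\log(1/\varepsilon)$.

In this paper, we determine the optimal size in every fixed dimension $d\ge2$. For points in $\{1,\dots,U\}^d$ with $U\ge1/\varepsilon$, it is $\Theta\big(\varepsilon^{-1}(\log^d(1/\varepsilon)+\log(\varepsilon U))\big)$ bits. The first term is the metric entropy of the $d$-dimensional copulas in the uniform norm. For $d\ge3$ both bounds are new. The upper bound comes from a simple object, the *corrected sample*. The lower bound comes from showing that a uniform approximation to the distribution function of a random point set must reveal logarithmically many bits per point.

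We also show that corrected samples can be merged. For $U$ polynomial in $1/\varepsilon$, this gives a one-pass algorithm that uses optimal space, which is new even in the plane.

## 1 Introduction

Many questions about a data set depend only on how many of its points fall in axis-parallel boxes. These counts determine the empirical distribution function, the selectivity of range queries, and the contingency table induced by any grid. When the data are too large to keep, a common approach is therefore to store a *summary* that gives every box count to within an $\varepsilon$ fraction of the number of points.

In one dimension this is the problem of quantile summaries, which is now well understood, even for streams [10, 12, 14]. In $d$ dimensions the standard summary is an $\varepsilon$-*approximation*, a subset of the data that has roughly the right fraction of its points in every box. Nikolov's discrepancy bound [16] gives $\varepsilon$-approximations with $O(\varepsilon^{-1}\log^{d-1/2}(1/\varepsilon))$ points; see [2] for a recent account. Storing the relative order of these points takes $O(\varepsilon^{-1}\log^{d+1/2}(1/\varepsilon))$ bits. Such subsets can also be maintained in streams and under merging, at the price of further logarithmic factors [1, 18].

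A summary need not be a subset of the data, however. Wei and Yi [21] showed that in the plane the optimal size is $\Theta(\varepsilon^{-1}\log^2(1/\varepsilon))$ bits, apart from the cost of the marginal distributions. For $d\ge3$ the optimal size has, to our knowledge, remained open. Lower bounds follow from the $L^2$ entropy of distribution functions [5], but the classical bound has logarithmic exponent $d-1$, and the small ball estimates of [4] raise this exponent only slightly. Sharp planar arguments in this area typically rest on Riesz products [11, 19], which use a product rule for Haar functions that fails in higher dimensions.

In this paper, we close the gap from both sides. We prove three results.

1. For points in $\{1,\dots,U\}^d$, there is a summary of $O(\varepsilon^{-1}\log^dU)$ bits that can be maintained under insertions and merges, for data sets of up to $2^{1/\sqrt\varepsilon}$ points (Theorem 1).
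2. The metric entropy of the $d$-dimensional copulas in the uniform norm is $\Theta(\varepsilon^{-1}\log^d(1/\varepsilon))$ (Theorem 2).
3. The optimal size of a summary is $\Theta\big(\varepsilon^{-1}(\log^d(1/\varepsilon)+\log(\varepsilon U))\big)$ bits for all $d\ge2$ and $U\ge1/\varepsilon$ (Theorem 3).

Our summary combines a random sample with a range tree [3], a structure also used in [21]. Its merging schedule uses the geometrically decreasing capacities of Karnin, Lang and Liberty [14]. Our lower bound follows Roth [17] and Halász [11] in testing against functions built from dyadic boxes of one volume. In place of a Riesz product over boxes, we take a product over the *points* and control it by a second moment calculation of the kind used for multiplicative chaos [13]. This calculation works in every dimension.

## 2 Preliminaries

We fix $d\ge2$. The letters $c$ and $C$ denote positive constants that depend only on $d$, as do all implied constants. We assume that $\varepsilon$ is smaller than a suitable constant. Logarithms and entropies are natural. We write $[U]=\{1,\dots,U\}$ and $a_+=\max\{a,0\}$, and we compare vectors coordinatewise.

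A *data set* is a nonempty finite multiset $X\subset[U]^d$. A summary of $X$ is a bit string, from which a decoder computes an estimate for each box $Q$. It is $\varepsilon$-*accurate* if every estimate is within $\varepsilon$ of $|X\cap Q|/|X|$. We let $s_d(\varepsilon,U)$ be the least $s$ for which there is a decoder under which every data set has an $\varepsilon$-accurate summary of at most $s$ bits. By inclusion-exclusion, it suffices to answer the *corner queries* $\{x:x\le y\}$ with error $2^{-d}\varepsilon$.

A *copula* is a distribution function on $[0,1]^d$ with uniform marginals. We use two standard facts [15]. Every copula $T$ satisfies $|T(y)-T(y')|\le\sum_i|y_i-y_i'|$. By Sklar's theorem, every distribution function $F$ on $\mathbb R^d$ with marginals $F_1,\dots,F_d$ can be written as $F(y)=T(F_1(y_1),\dots,F_d(y_d))$ for some copula $T$. We let $\mathcal N_d(\varepsilon)$ be the least number of balls of radius $\varepsilon$ in the uniform norm that cover all copulas.

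Finally, a *dyadic box* is a product of dyadic intervals. Its *shape* is the vector $j$ of the depths of these intervals, and $|j|=\sum_ij_i$. The boxes of any one shape form a partition.

## 3 The corrected sample

In this section, we define the corrected sample, describe how to compress it, and state its accuracy and size. Here and in Section 4 we assume that $U=2^\ell$ with $\ell\ge1$.

We begin with some intuition. A random sample estimates a count poorly when the count is large, because the sampling errors of many points accumulate. We can stop the accumulation by recording the error, coarsely, at regular intervals along the last coordinate. Between two records the error changes by only a few standard deviations, so each record costs $O(1)$ bits, whereas each sampled point costs $\Theta(\ell)$ bits. Balancing these two costs gives the optimal size.

### 3.1 Defining the corrected sample

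A *column* is a set $R=R'\times[U]$, where $R'$ is a dyadic box in $[U]^{d-1}$. Columns come in
$$L=(\ell+1)^{d-1}$$
shapes. We let $b$ be the power of $4$ with $(\ell+1)^{d-2}\le b<4(\ell+1)^{d-2}$.

We order the data points by their last coordinate, breaking ties as specified in Section 3.2, and denote this order by $\prec$. For a point $z$, we write $I_z=\{x:x\prec z\}$.

**Definition 3.1.** Let $p\le1$ be a power of $2$. A *corrected sample at rate $p$* consists of a sorted list $Y$ of data points, together with the following numbers. For each column $R$, call the $b$-th, $2b$-th, $3b$-th, … *largest* points of $Y\cap R$ the *markers* of $R$. For each marker $z$ of $R$ we store a *correction* $D(R,z)$, which is an integer multiple of $q=\sqrt b/p$.

The correction $D(R,z)$ is meant to cancel the sampling error in $R\cap I_z$. For an initial segment $I$ of the order, we estimate the number of data points in $R\cap I$ by
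$$f(R,I)=\frac{|Y\cap R\cap I|}{p}+D(R,z),$$
where $z$ is the largest marker of $R$ in $I$. The second term is omitted if there is no such marker. A corner query is a disjoint union of at most $L$ sets $R\cap I$ with a common $I$, and we answer it by adding their estimates.

A corrected sample is *raw* if it has rate $1$, contains all the points it represents, and has zero corrections. Its estimates are exact.

To encode a corrected sample we first write down $Y$, which determines the markers. For each marker $z$ of each column $R$ we then write the *increment*
$$\Delta(R,z)=D(R,z)-D(R,z^-)$$
in signed unary, in units of $q$. Here $z^-$ is the preceding marker of $R$, and the second term is zero if there is none. There are at most $L|Y|/b\le(\ell+1)|Y|$ markers in all, so the encoding has
$$O\Big(1+\ell|Y|+\sum_{R,z}|\Delta(R,z)|/q\Big)\ \text{bits.}\tag{1}$$

### 3.2 Compressing corrected samples

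A single operation serves both to build corrected samples and to merge them.

**Definition 3.2.** Consider a sequence of corrected samples of disjoint parts of the data, with lists $Y_i$, rates $p_i$ and estimates $f_i$. To *compress* them to a rate $p\le\min_ip_i$, we do the following.

1. Keep each point of $Y_i$ independently with probability $p/p_i$. Merge the kept points into one sorted list $Y$, breaking ties between lists by the index $i$.
2. For each column $R$ and each of its markers $z$ in $Y$, compute
$$\sum_if_i(R,I_z)-\frac{|Y\cap R\cap I_z|}{p}.$$
Round this number to one of the two nearest multiples of $\sqrt b/p$, at random and without bias, and store the result as $D(R,z)$.

The markers can be processed one at a time by scanning the inputs. Compression therefore takes polynomial time, and its workspace is proportional to the size of its input and output, plus a constant number of counters.

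### 3.3 Accuracy and size

A sequence of compressions, fixed in advance, is described by an ordered forest. Its leaves are raw, and each internal node $v$ is obtained by compressing its children to a rate $p_v<1$. We write $X_v$ for the set of data points below $v$. Ties in $\prec$ are broken by the left-to-right order of the leaves and then by position within a leaf, which agrees with Definition 3.2. A query is answered by adding the estimates of the roots.

The following two propositions show that accuracy and size are both governed by the sum of $p_u^{-2}$ over the internal nodes.

**Proposition 1.** *Let $V=\sum_up_u^{-2}$, where the sum is over all internal nodes. With probability at least $1-1/(2U)$, the number of points in every corner query is estimated to within $8(d+3)L\sqrt V$.*

*Proof.* See Appendix A. ∎

**Proposition 2.** *Let $v$ be an internal node such that $\sum_up_u^{-2}\le3p_v^{-2}$, where the sum is over the internal nodes of its subtree. Let $\mu=p_v|X_v|$ and $t\ge1$. With probability at least $1-(L+1)e^{-t}$, the corrected sample at $v$ takes $O(\mu\ell+Lt)$ bits.*

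*Proof.* See Appendix B. ∎

For example, if we compress $n$ raw points once, to a rate of order $L/(\varepsilon n)$, we obtain error $\varepsilon n$ with $O(L\ell/\varepsilon)=O(\varepsilon^{-1}\ell^d)$ bits.

## 4 Summarizing streams with corrected samples

We now show that the same size can be achieved without ever holding all the data. We work in the model of mergeable summaries [1]. We start with summaries of single points and merge summaries two at a time, in an arbitrary order that does not depend on our random choices. A stream is the special case in which each merge adds one point. The number of points is not known in advance.

**Theorem 1.** *There is a mergeable summary with the following property. For every sequence of merges on $n\ge2$ points of $[U]^d$, with probability at least $1-1/U$, the final summary is $\varepsilon$-accurate and every merge runs in polynomial time using*
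$$O\big((\varepsilon^{-1}+\log^2n)\log^dU\big)$$
*bits, including its input and output.*

*Proof.* Let $m$ be the least power of $2$ that is at least $2^{d+4}(d+3)L/\varepsilon$, and set
$$p(h,H)=\min\{1,\;m4^{-h}2^{-H}\}.$$
A *block of height $h$* is a corrected sample of $8^h$ data points. The summary of $n$ points stores $n$ and, for each $h\le H=\lfloor\log_8n\rfloor$, as many blocks of height $h$ as the $h$-th base-$8$ digit of $n$. These blocks have rate $p(h,H)$.

To merge two summaries, we compute the new values of $n$ and $H$. Each block whose rate exceeds $p(h,H)$ is compressed by itself to that rate. Then, for $h=0,1,\dots$, if there are at least eight blocks of height $h$, we compress eight of them to rate $p(h+1,H)$. Blocks of rate $1$ are raw, and we regard the maximal ones as the leaves of the resulting forest.

*Accuracy:* At most $n/8^h$ different sets of points occur as blocks of height $h$. Each occurs with a strictly decreasing sequence of rates. These rates are powers of $2$, and those below $1$ are at least $m4^{-h}2^{-H}$. Therefore
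$$V\le\frac43\sum_{h\le H}\frac n{8^h}\cdot\frac{16^h4^H}{m^2}\le\frac{3n^2}{m^2}.$$
By Proposition 1, with probability at least $1-1/(2U)$ every corner query has error at most $2^{-d}\varepsilon n$.

*Size:* For an internal node $v$ of height $h$, the same count within its subtree gives
$$\sum_up_u^{-2}\le\frac43\sum_{h'\le h}8^{h-h'}16^{h'-h}p_v^{-2}\le3p_v^{-2},$$
so Proposition 2 applies. A block of height $h$ in a summary with parameter $H$ has $\mu\le m2^{h-H}$. There are $O(n^2)$ blocks in the entire history. Taking $t=C\log(nU)$, we find that with probability at least $1-1/(2U)$ each of them takes
$$O\big(m2^{h-H}\ell+L\log(nU)\big)$$
bits. Raw blocks satisfy this bound trivially. A merge involves $O(1)$ blocks of each height, so it uses $O(m\ell+L\log n\log(nU))$ bits, which gives the result. ∎

## 5 The information content of a random point set

We turn now to the lower bound. The construction above suggests where to look: a sample of $M$ points, at a cost of order $\log M$ bits per point, gives an error equal to the weight of about $\log^{d-1}M$ sampled points. We show that a set of $M$ random points cannot be described more cheaply, even if an error of this order is allowed.

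For a positive integer $r$, set
$$\lambda=(r+1)^{d-2},\qquad M=\lambda2^r,\qquad J=\binom{r+d-1}{d-1}=\Theta(r^{d-1}).$$
Thus $J$ is the number of shapes of dyadic boxes of volume $2^{-r}$ in $[0,1)^d$. Let $X$ be a Poisson process of intensity $M$ on $[0,1)^d$, and let $F(y)=|\{x\in X:x\le y\}|$.

**Proposition 3.** *There are constants $c_1,c_2>0$ such that the following holds for all large $r$. Let $W$ be a discrete function of $X$, and let $\widehat F$ be a function determined by $W$. If $\mathbf E\|F-\widehat F\|_\infty^2\le(c_1J)^2$, then the entropy of $W$ satisfies $H(W)\ge c_2Mr$.*

The proof is in Appendix C. Here we explain its two steps.

Draw a second point set $X'$ from the conditional distribution of $X$ given $W$, and let $F'$ be its counting function. Then $F$ and $F'$ are uniformly close. We compare the two sets through their vectors $\theta,\theta'$ of wavelet-type coefficients on the boxes of volume $2^{-r}$.

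The first step is to show that $\theta$ and $\theta'$ are correlated. An $L^2$ argument cannot do this, because the part of $F$ described by $\theta$ has $L^2$ norm of order $J/\sqrt r$, which is smaller than the permitted error. That part does, however, have rare peaks of height of order $J$. We therefore integrate $F-F'$ against a positive weight that grows exponentially with the height of the peaks. This weight is far from linear pointwise. The main estimate is that it is nearly linear in $\theta$ when tested against $F-F'$.

The second step is to show that correlation requires information. If $\theta$ and $\theta'$ are correlated, then on average a point of $X$ lies where a certain function computed from $X'$ is of order $\sqrt r$ standard deviations above its mean. Placing a point there takes of order $r$ bits, and there are about $M$ points.

## 6 The optimal size of a summary

We now combine the two bounds. We first treat the dependence between the coordinates, and then add the cost of the marginals.

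### 6.1 The metric entropy of copulas

**Theorem 2.** *For every $d\ge2$, we have $\log\mathcal N_d(\varepsilon)=\Theta(\varepsilon^{-1}\log^d(1/\varepsilon))$.*

*Proof.* *Upper bound:* Let $U$ be the power of $2$ in $[1/\varepsilon,2/\varepsilon)$. For a copula $T$, the function $y\mapsto T(y/U)$ is the distribution function of a distribution on $[U]^d$. Round its masses to multiples of $1/n$, where $n=U^{d+1}$, keeping their sum equal to $1$. This gives a data set of $n$ points whose distribution function is within $\varepsilon$ of $T(y/U)$.

By Theorem 1, this data set has an $\varepsilon$-accurate summary of $O(\varepsilon^{-1}\log^d(1/\varepsilon))$ bits, and the decoder is deterministic. Since $T$ is Lipschitz, the summary determines $T$ to within $(d+2)\varepsilon$ everywhere. Rescaling $\varepsilon$ gives the bound.

*Lower bound:* Let $r$ be the largest integer with $M/J\le c_1/(4\varepsilon)$. Since $M/J=\Theta(2^r/r)$, we have $r=\Theta(\log(1/\varepsilon))$ and $M=\Theta(r^{d-1}/\varepsilon)$.

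Divide each axis into $M$ equal intervals. Record the number of points of $X$ in each of the $dM$ resulting slabs, and let $\Lambda$ be the largest of these numbers. Each is Poisson with mean $1$, so together they have entropy $O(M)$. They determine $K=|X|$, and they determine each marginal counting function to within $\Lambda$. Moreover $\mathbf Ee^{s\Lambda}\le dM\exp(e^s)$ for every $s>0$, so $(\mathbf E\Lambda^2)^{1/2}=o(r)$, which is $o(J)$.

When $K\ge1$, apply Sklar's theorem to $F/K$. Let $W$ consist of the slab counts and the index of a ball, in an optimal $\varepsilon$-cover, that contains the resulting copula. Then $W$ determines a function $\widehat F$ with $\|F-\widehat F\|_\infty\le\varepsilon K+d\Lambda$. Since $\mathbf EK^2\le4M^2$, the hypothesis of Proposition 3 holds for small $\varepsilon$. We conclude that
$$\log\mathcal N_d(\varepsilon)\ge c_2Mr-O(M)=\Omega(\varepsilon^{-1}\log^d(1/\varepsilon)).\qquad∎$$

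### 6.2 Summaries over an arbitrary universe

**Theorem 3.** *For every $d\ge2$ and every integer $U\ge1/\varepsilon$,*
$$s_d(\varepsilon,U)=\Theta\Big(\frac1\varepsilon\Big(\log^d\frac1\varepsilon+\log(\varepsilon U)\Big)\Big).$$
*The lower bound holds for data sets of size polynomial in $1/\varepsilon$. It also holds for randomized summaries that are $\varepsilon$-accurate with probability at least $2/3$, even if the random bits are shared with the decoder for free.*

*Proof.* *Upper bound:* Write the empirical distribution function as $T(F_1,\dots,F_d)$. Store $T$ to within $\varepsilon$ using Theorem 2, and store each $F_i$ rounded down to a multiple of $\varepsilon$. A rounded marginal is a nondecreasing function on $[U]$, so there are at most $\binom{U+\lfloor1/\varepsilon\rfloor}{U}$ choices for it, and it takes $O(\varepsilon^{-1}\log(2\varepsilon U))$ bits. Corner queries are then answered to within $(d+1)\varepsilon$, and we rescale $\varepsilon$.

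*Lower bound:* Call a family of data sets *separated* if any two of them differ by more than $2\varepsilon$ in the fraction of points in some box. For some setting of the random bits, two thirds of such a family have accurate summaries, and these summaries must be distinct. It therefore suffices to exhibit a separated family for each of the two terms.

For the first term, take a maximal family of copulas at pairwise distance greater than $(2d+4)\varepsilon$. It has at least $\mathcal N_d((2d+4)\varepsilon)$ members. Convert each to a data set as in the proof of Theorem 2, using a grid of side $\lceil1/\varepsilon\rceil\le U$. Restricting to the grid loses at most $2d\varepsilon$ of the distance and rounding loses at most $2\varepsilon$, so the data sets are separated.

For the second term, let $k=\lfloor1/(3\varepsilon)\rfloor$. Choose one point in each of $k$ disjoint intervals of length $\lfloor U/k\rfloor$ along the first axis, with the other coordinates fixed. This gives $\lfloor U/k\rfloor^k$ separated data sets. ∎

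Comparing Theorems 1 and 3 yields the following.

**Corollary.** *Let $U\ge1/\varepsilon$ be bounded by a fixed power of $1/\varepsilon$. For streams of up to $2^{1/\sqrt\varepsilon}$ points, the space needed to compute an $\varepsilon$-accurate summary in one pass, with probability at least $2/3$, is $\Theta(\varepsilon^{-1}\log^d(1/\varepsilon))$ bits. The same holds for mergeable summaries.*

The constants in the corollary also depend on the fixed power.

## 7 Conclusion

In this paper, we determined how many bits are needed to approximate all box counts of a data set in any fixed dimension, through the following contributions.

- A new summary, the corrected sample, which consists of $O(\varepsilon^{-1}\log^{d-1}U)$ randomly sampled points and $O(\log U)$ bits of corrections per point.
- A way of merging corrected samples that loses only a constant factor in accuracy.
- A matching lower bound, based on the mutual information between a random point set and any uniform approximation to its distribution function.

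The two terms in Theorem 3 have separate meanings. The term $\varepsilon^{-1}\log(\varepsilon U)$ is the cost of the marginals. The term $\varepsilon^{-1}\log^d(1/\varepsilon)$ is the cost of the dependence between the coordinates, and it does not grow with the universe.

Our results have limitations. Theorem 3 is tight for every $U\ge1/\varepsilon$, but our one-pass algorithm matches it only when $U$ is polynomial in $1/\varepsilon$, and we do not know whether one pass suffices for much larger universes. The algorithm is also randomized and assumes that the input does not depend on its random choices. Finally, we have made no attempt to optimize the dependence of the constants on $d$.

## A Proof of Proposition 1

We write the error as a sum of a sampling term and a rounding term, and bound the moment generating function of each. We use the following notation here and in Appendix B.

Give each data point $x$ an independent *priority* $\pi_x$, uniform on $[0,1]$, and set $Y_u=\{x\in X_u:\pi_x\le p_u\}$. This produces the correct joint distribution of the lists. For $x\in X_u$, let
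$$w_{u,x}=\mathbf 1\{\pi_x\le p_u\}/p_u.$$
The priorities determine all the markers. Because markers are counted from the top of a column, whether $z$ is a marker depends only on the priorities of $z$ and of the points above it in that column.

Let $\eta_{u,R,z}$ be the error made in rounding $D_u(R,z)$. Given all the priorities and the earlier roundings, it has mean zero and lies in an interval of length $q_u=\sqrt b/p_u$. By Hoeffding's lemma, for any coefficients $\alpha_{u,R,z}$ determined by the priorities,
$$\mathbf E\Big[\exp\Big(s\sum\alpha_{u,R,z}\eta_{u,R,z}\Big)\,\Big|\,\pi\Big]\le\exp\Big(\frac{s^2}8\sum\alpha_{u,R,z}^2q_u^2\Big).\tag{2}$$

*Decomposing the error:* Fix a corner query and one of its columns $R$. For a node $u$, let $e_u(I)=f_u(R,I)-|X_u\cap R\cap I|$. This is zero at a leaf. At an internal node, let $z$ be the largest marker of $u$ in $R\cap I$ and set $I'=I_z$. If there is no such marker, set $I'=\emptyset$. Definition 3.2 gives
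$$e_u(I)=\sum_{x\in X_u\cap R\cap(I\setminus I')}(w_{u,x}-1)+\eta_{u,R,z}+\sum_{u'\text{ child of }u}e_{u'}(I'),$$
where the rounding term is absent if $z$ does not exist.

We apply this identity recursively from the roots. Each internal node $u$ receives a segment $I_u$ and passes a segment $I_u'\subset I_u$ to its children. Call $X_u\cap R\cap(I_u\setminus I'_u)$ the *window* of $u$ in $R$. The windows are disjoint, and the window of $u$ contains at most $b$ points of $Y_u$.

For a point $x$ in the window of $u$, write $w_x=w_{u,x}$. Summing over the at most $L$ disjoint columns of the query, we find that its error is $A+B$, where
$$A=\sum_{x\text{ in a window}}(w_x-1),\qquad\sum_{x\text{ in a window}}w_x^2\le LbV,\tag{3}$$
and $B$ is a sum of at most $L$ distinct rounding errors from each internal node.

*Bounding the sampling term:* Reveal the priorities one column at a time, in decreasing order within each column. A point $x$ lies in $I'_u$ exactly when some marker $z\succ x$ of $u$ lies in $I_u$. By induction from the root, membership of $x$ in $I_u$ and in $I'_u$ is therefore determined by the priorities of the points above $x$. Thus we know which window, if any, contains $x$ before $\pi_x$ is revealed.

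Let $|s|\le1/(2\sqrt V)$, so that $|sw_x|\le1/2$. We have $e^{y-y^2}\le1+y$ for $|y|\le1/2$, and $w_x$ has conditional mean $1$. Hence
$$\mathbf E\big[e^{s(w_x-1)-s^2w_x^2}\,\big|\,\text{priorities revealed earlier}\big]\le e^{-s}(1+s)\le1.$$
Multiplying these bounds and using (3) gives $\mathbf Ee^{sA}\le\exp(s^2LbV)$.

*Obtaining the result:* Together with (2), this gives $\mathbf Ee^{s(A+B)}\le\exp(\frac98s^2LbV)$. For $s=\pm1/(2b\sqrt V)$, the exponent is at most $L/b\le\ell+1$. By Markov's inequality,
$$\mathbf P\big(|A+B|>2b\sqrt V(d+3)(\ell+1)\big)\le2e^{-(d+2)(\ell+1)}.$$
Since $b(\ell+1)\le4L$, a union bound over the $U^d$ corner queries completes the proof. ∎

## B Proof of Proposition 2

Since $\mathbf Ee^{|Y_v|}\le e^{2\mu}$, we have $|Y_v|\le2\mu+t$ except with probability $e^{-t}$. In that case the columns of any one shape contain at most $k=\lfloor(2\mu+t)/b\rfloor$ markers of $v$. We fix a shape and bound the sum of $|\Delta(R,z)|$ over its markers. We do so by bounding every signed sum of these increments.

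Scan the columns of this shape in a fixed order, and scan each column from top to bottom. Fix $\sigma\in\{-1,1\}^k$. Give the $i$-th marker $z$ of $v$ in this scan the sign $s_v(z)=\sigma_i$ if $i\le k$, and the sign $0$ otherwise. Let
$$T_\sigma=\sum_zs_v(z)\Delta_v(z),$$
where we drop the column from the notation.

*Expanding the signed sum:* For an internal node $u$ and $x\in X_u$, let $\mathrm{next}_u(x)$ be the smallest marker of $u$ strictly above $x$ in its column, if one exists. Let $u(x)$ be the child of $u$ that contains $x$. At any node, the correction used for a segment $I$ is the sum of the increments at the markers in $I$. Definition 3.2 therefore gives
$$\Delta_u(z)=\sum_{x:\,\mathrm{next}_u(x)=z}\big(w_{u(x),x}-w_{u,x}+\Delta_{u(x)}(x)\big)+\eta_{u,z}-\eta_{u,z^-}.$$
Here $\Delta_{u(x)}(x)=0$ unless $x$ is a marker of $u(x)$, and the last term is absent if $z^-$ does not exist.

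Working down from $v$, define $g_u(x)=s_u(\mathrm{next}_u(x))$, with $g_u(x)=0$ if $\mathrm{next}_u(x)$ does not exist. For each child $u'$ of $u$, let $s_{u'}$ be the restriction of $g_u$ to the markers of $u'$. Since the increments at leaves are zero, repeated substitution gives
$$T_\sigma=\sum_{x\in X_v}Z_x+\sum_{u,z}\big(s_u(z)-g_u(z)\big)\eta_{u,z},\qquad Z_x=\sum_{u:\,x\in X_u}g_u(x)\big(w_{u(x),x}-w_{u,x}\big),$$
where $u$ ranges over the internal nodes of the subtree of $v$.

*Bounding the sampling term:* Reveal the priorities in the order of the scan. By induction from $v$, all the coefficients $g_u(x)\in\{-1,0,1\}$ are known before $\pi_x$ is revealed.

Along the path from the leaf containing $x$ up to $v$, the weights $w_{u,x}$ form a martingale that starts at $1$. They increase to at most $1/p_v$ and may then drop to zero, where they stay. So, conditionally, $Z_x$ has mean zero, variance at most $1/p_v$, and absolute value at most $2/p_v$.

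Take $s=1/(2q_v)\le p_v/2$. Using $e^y\le1+y+y^2$ for $|y|\le1$, we obtain
$$\mathbf E\exp\Big(s\sum_xZ_x\Big)\le\exp\big(s^2|X_v|/p_v\big)=\exp\big(\mu/(4b)\big).$$

*Bounding the rounding term:* In each column, list the value $0$ followed by the values of $s_u$ from top to bottom. The coefficient $s_u(z)-g_u(z)$ is nonzero exactly where this sequence changes value. For $u=v$ there are at most $k+1$ changes over all the columns. The sequence of a child is obtained from that of its parent by deleting and repeating entries, so it has no more changes.

Each coefficient has absolute value at most $2$, and $\sum_uq_u^2\le3q_v^2$ by hypothesis. By (2), the rounding term therefore contributes a factor of at most $e^{k+1}$ to $\mathbf Ee^{sT_\sigma}$.

*Obtaining the result:* By Markov's inequality and a union bound over $\sigma$,
$$\max_\sigma T_\sigma\le2q_v(\mu/b+2k+1+t)$$
except with probability $e^{-t}$. When $|Y_v|\le2\mu+t$, the left side equals $\sum_z|\Delta_v(z)|$. Summing over the $L$ shapes shows that the last term of (1) is $O(L\mu/b+Lt)=O(\mu\ell+Lt)$. The other terms of (1) obey the same bound, since $\ell\le L$. ∎

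## C Proof of Proposition 3

We prove the proposition through a sequence of lemmas. We first bound the overlaps between dyadic boxes, and use these bounds to show that the exponential weight is nearly linear. We then carry out the two steps described in Section 5.

Throughout, $\gamma>0$ is a small constant to be chosen at the end, and
$$\beta=\gamma/\lambda.$$
The constants $C$ do not depend on $\gamma$. Integrals and inner products of functions are over $[0,1)^d$.

Let $\mathcal R$ be the set of the $J2^r$ dyadic boxes of volume $2^{-r}$. Let $\psi$ take the values $1,-1,-1,1$ on the four quarters of $[0,1)$, and let $\varphi(x)=\int_x^1\psi$. Both functions have mean zero and are bounded by $1$, and $\int\varphi^2=1/48$. For $R\in\mathcal R$, let $\psi_R$ and $\varphi_R$ be their $d$-fold tensor products, rescaled to $R$ and extended by zero. Then $\int_{y\ge x}\psi_R(y)\,dy=2^{-r}\varphi_R(x)$ for all $x$.

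Define $\theta_R=\sum_{x\in X}\varphi_R(x)$. With $\alpha=48^{-d}$, we have
$$\langle F,\psi_R\rangle=2^{-r}\theta_R,\qquad\mathbf E\sum_{R\in\mathcal R}\theta_R^2=\alpha MJ.\tag{4}$$
Finally, let
$$g(x,y)=\sum_{R\in\mathcal R}\varphi_R(x)\psi_R(y),\qquad G(y)=\sum_{x\in X}g(x,y)=\sum_{R\in\mathcal R}\theta_R\psi_R(y).$$

### C.1 Overlaps of dyadic boxes

Let $t_i(x,y)$ be the number of leading binary digits that $x_i$ and $y_i$ share, and let
$$a(x,y)=\sum_it_i(x,y)-r.$$
Let $N_k(x,y)$ be the number of dyadic boxes of volume $2^{-k}$ that contain both points, and write $N=N_r$. Note that $|g|\le N$.

The number $N_k$ counts the shapes $j\le t$ with $|j|=k$. For $0\le i\le r$ and $k=r-i$, the vector $t-j$ is nonnegative with sum $a+i$. It follows that
$$N_{r-i}\le\min\{(a+i+1)_+,\,r+1\}^{d-1}\le\min\big\{C2^{(a+i)/16},\;\lambda(a+i+1)_+\big\}.\tag{5}$$
In particular, $\beta N\le\gamma(a+1)_+$.

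Let $S$ be a sum of $d$ independent geometric random variables $S_i$ with $\mathbf P(S_i\ge s)=2^{-s}$ for $s=0,1,\dots$. Then $\mathbf E2^{S/2}<\infty$. We use the following observation repeatedly:

$(*)$ If $x$ is uniform in a dyadic box of volume $2^{-k}$, then for every $y$ the variable $a(x,y)$ is stochastically at most $k-r+S$.

It holds because the digits of $x$ that the box does not fix are independent fair bits.

**Lemma C.1.** *Let $u=e^{\beta g}-1$ and $\Gamma(y,y')=M\int u(x,y)u(x,y')\,dx$. For sufficiently small $\gamma$, the following hold.*

1. *For every $y$, $\;M\int N(x,y)^4e^{2\beta N(x,y)}\,dx\le C\lambda J$.*
2. *With $a=a(y,y')$, we have $|\Gamma(y,y')|\le C\beta^2\lambda2^{a/16}$ and $e^{|\Gamma(y,y')|}\le2\cdot2^{a_+/8}$.*

*Proof.* For the first claim, write one factor of $N$ as a sum over the $J$ boxes $R\in\mathcal R$ that contain $y$. By (5) and $(*)$, the left side is at most
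$$MJ2^{-r}\,\mathbf E\big[(S+1)^{3(d-1)}e^{2\gamma(S+1)}\big]\le C\lambda J.$$

For the second claim, we use $|u|\le\beta Ne^{\beta N}$ to write
$$|\Gamma(y,y')|\le M\beta^2\sum_{R\ni y,\;R'\ni y'}\int_{R\cap R'}e^{\beta N(x,y)+\beta N(x,y')}\,dx.$$
Let $j,j'$ be the shapes of $R,R'$, let $j\wedge j'$ be their coordinatewise minimum, and set $i=r-|j\wedge j'|$. The boxes intersect exactly when $j\wedge j'\le t(y,y')$, and their intersection is then a dyadic box of volume $2^{-r-i}$.

By Cauchy–Schwarz and $(*)$, the average of the integrand over this box is at most $\mathbf Ee^{2\gamma(i+S+1)}\le C2^{i/4}$. At most $(i+1)^{2d}$ pairs of shapes have a given minimum. Therefore
$$|\Gamma(y,y')|\le C\beta^2\lambda\sum_{i=0}^r2^{-i/2}N_{r-i}(y,y').$$
The two bounds in (5) now give $|\Gamma|\le C\beta^2\lambda2^{a/16}$ and $|\Gamma|\le C\gamma^2(a_++1)$. For small $\gamma$, the latter implies the stated bound on $e^{|\Gamma|}$. ∎

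### C.2 The exponential weight is nearly linear

For $j\in\{0,1,\dots\}^d$, let $A_j$ be the operator that averages a function over each dyadic box of shape $j$. Let $P_j$ be the tensor product of the one-dimensional operators $A_{j_i}-A_{j_i-1}$, where $A_{-1}=0$. The $P_j$ are the projections of the Haar decomposition. They are mutually orthogonal, they sum to the identity, and $\|P_jf\|_2\le\|A_jf\|_2$. The rank of $P_j$ lies between $2^{|j|-d}$ and $2^{|j|}$.

We define a pair of dual norms by
$$\|f\|_\pm^2=\sum_j2^{\pm(|j|-r)_+/2}\|P_jf\|_2^2,$$
so that $|\langle f,f'\rangle|\le\|f\|_+\|f'\|_-$. Our weight is the positive function
$$\Psi(y)=\frac{e^{\beta G(y)}}{\mathbf Ee^{\beta G(y)}}=e^{-M\int u(x,y)\,dx}\prod_{x\in X}\big(1+u(x,y)\big).$$

**Lemma C.2.** *We have $\mathbf E(\int\Psi)^2\le C$ and $\mathbf E\|\Psi-1-\beta G\|_-^2\le C\beta^4\lambda^2J$.*

*Proof.* Let
$$\Psi_1(y)=\sum_{x\in X}u(x,y)-M\int u(x,y)\,dx,\qquad\Psi_2=\Psi-1-\Psi_1.$$
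The exponential formula for Poisson processes gives $\mathbf E\Psi(y)=1$ and $\mathbf E\Psi(y)\Psi(y')=e^{\Gamma(y,y')}$. The first claim now follows from Lemma C.1 and $(*)$.

We also have $\mathbf E\Psi_1(y)\Psi_1(y')=\Gamma(y,y')$. Reweighting by $\Psi(y)$ turns $X$ into a Poisson process of intensity $M(1+u(\cdot,y))$, so $\mathbf E\Psi(y)\Psi_1(y')=\Gamma(y,y')$ as well. Hence, by Lemma C.1,
$$\mathbf E\Psi_2(y)\Psi_2(y')=e^\Gamma-1-\Gamma\le\Gamma^2e^{|\Gamma|}\le C\beta^4\lambda^2\big(2^{a/8}+2^{a/4}\big).$$
The quantity $\mathbf E\|A_j\Psi_2\|_2^2$ is the average of the left side over pairs $y,y'$ in a common box of shape $j$. By $(*)$,
$$\mathbf E\|P_j\Psi_2\|_2^2\le C\beta^4\lambda^2\big(2^{(|j|-r)/8}+2^{(|j|-r)/4}\big).$$
There are at most $(k+1)^{d-1}$ shapes with $|j|=k$, so
$$\mathbf E\|\Psi_2\|_-^2\le C\beta^4\lambda^2\sum_{k\ge0}(k+1)^{d-1}2^{-|k-r|/8}\le C\beta^4\lambda^2J.$$

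It remains to compare $\Psi_1$ with $\beta G$. Since $\int g(x,y)\,dx=0$, their difference at $y$ is a centered Poisson sum with variance $M\int(u-\beta g)^2\,dx$. We have $|u-\beta g|\le\beta^2N^2e^{\beta N}$, so Lemma C.1 bounds this variance by $C\beta^4\lambda J$. The claim follows because $\|\cdot\|_-\le\|\cdot\|_2$ and $\lambda\ge1$. ∎

### C.3 Uniform closeness forces correlation

Lemma C.2 lets us replace $\Psi$ by its linear part when we test against a function with small $\|\cdot\|_+$ norm. To arrange this for $F-F'$, we reveal the coarse Haar coefficients of $F$ in addition to $W$. The next lemma shows that this costs little.

**Lemma C.3.** *For large $r$, there is a discrete function $W'$ of $X$ with $H(W')\le C\gamma^{3/2}J2^r$ and the following property. If $X'$ has the same distribution as $X$ and almost surely the same value of $W'$, then its counting function $F'$ satisfies*
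$$\mathbf E\|F-F'\|_+^2\le C\gamma^{-3/2}\lambda J.$$

*Proof.* In one dimension, $(A_k-A_{k-1})\mathbf 1_{[x,1)}$ is bounded by $1$ and supported on an interval of length at most $2^{1-k}$. Writing $\widetilde F=F-\mathbf EF$, we therefore have
$$\mathbf E\|P_j\widetilde F\|_2^2=M\int\|P_j\mathbf 1_{\{y\ge x\}}\|_2^2\,dx\le2^dM2^{-|j|}.\tag{6}$$

Choose the integer $r'$ so that $\gamma^{3/2}\le2^{r'-r}<2\gamma^{3/2}$. Let $W'$ consist of the orthonormal Haar coefficients of $\widetilde F$ with $|j|\le r'$, each rounded to the nearest multiple of $\delta=\sqrt M\,2^{-r'}$.

By (6), the rounded coefficients of a shape with $|j|=k$ have average second moment at most $C4^{r'-k}$ in units of $\delta^2$. An integer random variable $Z$ has entropy at most $C+\frac12\log(1+\mathbf EZ^2)$. By concavity of the logarithm,
$$H(W')\le C\sum_{k\le r'}(k+1)^{d-1}2^k(1+r'-k)\le CJ2^{r'}\le C\gamma^{3/2}J2^r.$$

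The recorded coefficients, of which there are at most $CJ2^{r'}$, differ by at most $\delta$ between $F$ and $F'$. Using (6) for the remaining coefficients gives
$$\mathbf E\|F-F'\|_+^2\le CJ2^{r'}\delta^2+CM\sum_{k>r'}(k+1)^{d-1}2^{(k-r')/2-k}\le CJM2^{-r'}\le C\gamma^{-3/2}\lambda J.\qquad∎$$

From now on, let $X'$ be a conditionally independent copy of $X$ given $(W,W')$, and let $\theta'$ be its coefficient vector. We take $c_1=\gamma^2$.

**Lemma C.4.** *For sufficiently small $\gamma$, we have $\mathbf E\langle\theta,\theta'\rangle\ge\alpha MJ/2$.*

*Proof.* We write
$$\beta\langle F-F',G\rangle=\langle F-F',\Psi-1\rangle-\langle F-F',\Psi-1-\beta G\rangle.$$
Since $\Psi$ is positive, the first term on the right is at most $\|F-F'\|_\infty(1+\int\Psi)$. The two point sets share the function $\widehat F$, so $\mathbf E\|F-F'\|_\infty^2\le(2\gamma^2J)^2$. By Cauchy–Schwarz and Lemma C.2, the first term has expectation at most $C\gamma^2J$.

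By Lemmas C.2 and C.3, the expected absolute value of the second term is at most
$$C\big(\gamma^{-3/2}\lambda J\big)^{1/2}\big(\beta^4\lambda^2J\big)^{1/2}=C\gamma^{5/4}\lambda^{-1/2}J\le C\gamma^{5/4}J.$$

By (4), the left side has expectation
$$\beta2^{-r}\,\mathbf E\langle\theta-\theta',\theta\rangle=\frac\gamma M\big(\alpha MJ-\mathbf E\langle\theta,\theta'\rangle\big).$$
Thus $\mathbf E\langle\theta,\theta'\rangle\ge(\alpha-C\gamma^{1/4})MJ$. ∎

### C.4 Correlation requires information

**Lemma C.5.** *We have $\beta\,\mathbf E\langle\theta,\theta'\rangle\le H(W)+H(W')+2M+C\gamma^2J2^r$.*

*Proof.* Let $f=\sum_R\theta'_R\varphi_R$, so that $\langle\theta,\theta'\rangle=\sum_{x\in X}f(x)$. Let $K=|X|$ and $Z=\int e^{\beta f}$.

We use the Donsker–Varadhan inequality [8], which states that $\mathbf E_Qh\le D(Q\|P)+\log\mathbf E_Pe^h$ for probability distributions $P,Q$ and bounded $h$. We take $Q$ to be the distribution of $X$ given $(K,X')$, and $P$ to be its distribution given $K$ alone. Under $P$ the points are independent and uniform. Averaging over $(K,X')$ gives
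$$\beta\,\mathbf E\langle\theta,\theta'\rangle\le I(X;X'\mid K)+\mathbf E[K\log Z].$$
Since $X'$ depends on $X$ only through $(W,W')$, the data processing inequality [6] bounds the first term by $H(W)+H(W')$.

For the second term, note that $f(x)=\sum_{x'\in X'}\kappa(x,x')$, where $\kappa(x,x')=\sum_R\varphi_R(x)\varphi_R(x')$. This kernel has mean zero in each variable and satisfies $|\kappa|\le N$. Since $X'$ is a Poisson process and $N^2\le N^4$, Lemma C.1 gives
$$\mathbf Ee^{\beta f(x)}=\exp\Big(M\int\big(e^{\beta\kappa}-1-\beta\kappa\big)\,dx'\Big)\le\exp(C\beta^2\lambda J).$$
We have $Z\ge1$ by Jensen's inequality, and $(1+\log z)^2$ is concave for $z\ge1$. Therefore
$$\mathbf E[K\log Z]\le(\mathbf EK^2)^{1/2}(1+\log\mathbf EZ)\le2M(1+C\beta^2\lambda J).$$
The lemma follows because $M\beta^2\lambda=\gamma^22^r$. ∎

We can now finish the proof of Proposition 3. Since $\beta M=\gamma2^r$, Lemmas C.3, C.4 and C.5 give
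$$H(W)\ge\Big(\frac{\alpha\gamma}2-C\gamma^{3/2}-C\gamma^2\Big)J2^r-2M.$$
We fix $\gamma$ small enough that the lemmas hold and the coefficient in parentheses is positive. Since $J2^r=MJ/\lambda=\Theta(Mr)$, the right side is at least $c_2Mr$ for large $r$. ∎

The standard facts used above about Poisson processes can be found in [7], and those about moment generating functions in [9].

## References

[1] P. K. Agarwal, G. Cormode, Z. Huang, J. M. Phillips, Z. Wei, and K. Yi, "Mergeable summaries," *ACM Transactions on Database Systems*, vol. 38, 2013.

[2] N. Bansal and A. Nikolov, "Discrepancy theory: An algorithmic and geometric perspective," arXiv:2608.00140, 2026.

[3] J. L. Bentley, "Multidimensional divide-and-conquer," *Communications of the ACM*, vol. 23, 1980.

[4] D. Bilyk, M. T. Lacey, and A. Vagharshakyan, "On the small ball inequality in all dimensions," *Journal of Functional Analysis*, vol. 254, 2008.

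[5] R. Blei, F. Gao, and W. V. Li, "Metric entropy of high dimensional distributions," *Proceedings of the American Mathematical Society*, vol. 135, 2007.

[6] T. M. Cover and J. A. Thomas, *Elements of Information Theory*, 2nd ed. Wiley, 2006.

[7] D. J. Daley and D. Vere-Jones, *An Introduction to the Theory of Point Processes*, 2nd ed. Springer, 2003.

[8] M. D. Donsker and S. R. S. Varadhan, "Asymptotic evaluation of certain Markov process expectations for large time, I," *Communications on Pure and Applied Mathematics*, vol. 28, 1975.

[9] D. P. Dubhashi and A. Panconesi, *Concentration of Measure for the Analysis of Randomized Algorithms*. Cambridge University Press, 2009.

[10] M. Greenwald and S. Khanna, "Space-efficient online computation of quantile summaries," in *Proceedings of SIGMOD*, 2001.

[11] G. Halász, "On Roth's method in the theory of irregularities of point distributions," in *Recent Progress in Analytic Number Theory*, vol. 2. Academic Press, 1981.

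[12] M. Gupta, M. Singhal, and H. Wu, "Optimal quantile estimation: Beyond the comparison model," in *Proceedings of FOCS*, 2024.

[13] J.-P. Kahane, "Sur le chaos multiplicatif," *Annales des Sciences Mathématiques du Québec*, vol. 9, 1985.

[14] Z. Karnin, K. Lang, and E. Liberty, "Optimal quantile approximation in streams," in *Proceedings of FOCS*, 2016.

[15] R. B. Nelsen, *An Introduction to Copulas*, 2nd ed. Springer, 2006.

[16] A. Nikolov, "Tighter bounds for the discrepancy of boxes and polytopes," *Mathematika*, vol. 63, 2017.

[17] K. F. Roth, "On irregularities of distribution," *Mathematika*, vol. 1, 1954.

[18] S. Suri, C. D. Tóth, and Y. Zhou, "Range counting over multidimensional data streams," *Discrete & Computational Geometry*, vol. 36, 2006.

[19] M. Talagrand, "The small ball problem for the Brownian sheet," *Annals of Probability*, vol. 22, 1994.

[20] Z. Wei and K. Yi, "The space complexity of 2-dimensional approximate range counting," in *Proceedings of SODA*, 2013.

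[21] Z. Wei and K. Yi, "Tight space bounds for two-dimensional approximate range counting," *ACM Transactions on Algorithms*, vol. 14, 2018. A preliminary version appeared as [20].
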